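# High-energy eigenfunctions of generic perturbations of the Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the semiclassical measures of $\Delta_g+V$ and of $\Delta_g$ on a closed manifold when the smooth potential, or the smooth metric, is generic in the sense of Baire. We prove that they are exactly the semiclassical measures of real quasimodes of infinite order. This rests on a fact valid for every metric and potential: such a quasimode is, up to $O(\lambda^{-\infty})$, an exact eigenfunction for an $O(\lambda^{-\infty})$ perturbation of the potential or of the conformal factor. We deduce that (i) for a generic metric in any dimension, true eigenfunctions concentrate all their mass on each nonresonant elliptic closed geodesic and on each Diophantine invariant torus, together with their time reversals; (ii) on a closed surface, metrics violating quantum unique ergodicity are $C^2$-dense outside the closure of the Anosov metrics; and (iii) for a generic smooth potential on $\mathbb S^2$, the set of semiclassical measures has a complete and explicit description.

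## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\ge2$, let $\Delta_g$ be its positive Laplacian, and let $V\in C^\infty(M;\mathbb R)$. The concentration in phase space of the eigenfunctions of $H=\Delta_g+V$,
$$Hu=\lambda^2u,\qquad \|u\|_{L^2}=1,$$
is measured by the Wigner distributions
$$W_h[u](a)=\langle u,\operatorname{Op}_h(a)u\rangle,\qquad a\in C_c^\infty(T^*M),\quad h=\lambda^{-1}.$$
Their accumulation points as $\lambda\to\infty$ are the semiclassical defect measures of $H$. They form a closed set $\mathcal M_{\rm sc}(H)$ of probability measures on $S^*M$, all invariant under the geodesic flow.

Deciding which invariant measures occur is the central problem of the subject. On the round sphere all of them do [JZ]. Verdasco [Ve] proved that this survives the addition of finitely many point scatterers, and that antipodal scatterers can even produce non-invariant measures. A smooth potential has the opposite effect: Macià and Rivière [MR1, MR2] showed that it forces a second invariance property. In negative curvature there are strong restrictions [An, DJ], and the quantum unique ergodicity (QUE) conjecture predicts that only the Liouville measure occurs.

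The existence statements above depend on explicit eigenfunctions. Without symmetry, microlocal analysis yields only approximate solutions. We call *quasimode* of $H$ a sequence $(\lambda_n,u_n)$ such that
$$\lambda_n\to\infty,\qquad \|u_n\|_{L^2}=1,\qquad \|(H-\lambda_n^2)u_n\|_{L^2}=O(\lambda_n^{-\infty}).\tag{1.1}$$
We write $\mathcal M_{\rm qm}(H)$ for the set of semiclassical defect measures of *real-valued* quasimodes. Quasimodes have long been available for stable closed geodesics and invariant tori [BL, Ra, CdV, La, Po]. However, as Arnold [Ar] pointed out, a quasimode may be spread over several eigenfunctions, none of which resembles it.

In this paper we show that, generically, this obstruction is invisible at the level of semiclassical measures. Let $\mathcal X$ be any one of the following spaces of operators, with the $C^\infty$ topology on the coefficients:

- **(P)** the operators $\Delta_g+V$, with $g$ fixed and $V$ arbitrary;
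- **(C)** the operators $\Delta_g$, with $g$ in a fixed conformal class;
- **(M)** the operators $\Delta_g$, with $g$ arbitrary.

These are Baire spaces. A property is *generic* if it holds on a residual subset. Our main result is the following.

**Theorem 1.1.** *For generic $H\in\mathcal X$,*
$$\mathcal M_{\rm sc}(H)=\mathcal M_{\rm qm}(H).$$

**Remark.** The restriction to real quasimodes is necessary. A generic $H$ has simple spectrum, so its semiclassical measures are invariant under time reversal $\iota(x,\xi)=(x,-\xi)$. We write $\mu^{\rm sym}=\frac12(\mu+\iota_*\mu)$.

Theorem 1.1 will be deduced from a statement that involves no genericity and no dynamical assumption.

**Theorem 1.2.** *Let $H\in\mathcal X$ and let $(\lambda_n,u_n)$ be a real quasimode of $H$. For all large $n$ there is $H_n'\in\mathcal X$ having $\lambda_n^2$ as a simple eigenvalue, with a normalized eigenfunction $\psi_n$, such that*

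1. *the coefficients of $H_n'-H$ are $O(\lambda_n^{-\infty})$ in every $C^k$ norm;*
2. *$\|\psi_n-u_n\|_{L^2}=O(\lambda_n^{-\infty})$.*

To state the applications we need some terminology. A closed geodesic $\gamma$ is *nonresonant elliptic* if its linear Poincaré map has eigenvalues $e^{\pm i\alpha_1},\dots,e^{\pm i\alpha_{d-1}}$, with $\alpha_1,\dots,\alpha_{d-1},\pi$ linearly independent over $\mathbb Q$. A *Diophantine torus* is a smooth invariant Lagrangian torus $\Lambda\subset S^*M$ on which the flow is smoothly conjugate to a linear flow with Diophantine frequency vector. The invariant probability measures on these sets are denoted by $\delta_\gamma$ and $m_\Lambda$.

**Theorem 1.3.** *For a generic metric $g$ on $M$, and for a generic metric in any conformal class, the following holds.*

1. *Let $\gamma_1,\dots,\gamma_m$ be nonresonant elliptic closed geodesics with disjoint images, and let $p_i\ge0$ satisfy $\sum p_i=1$. Some sequence of eigenfunctions of $\Delta_g$ has semiclassical measure $\sum p_i\delta_{\gamma_i}^{\rm sym}$. It can be chosen so that*
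$$\|\psi_n\|_{L^p}\ge c\,\lambda_n^{\frac{d-1}2\left(\frac12-\frac1p\right)}\qquad\text{for all }p>2.$$
2. *For every Diophantine torus $\Lambda$, we have $m_\Lambda^{\rm sym}\in\mathcal M_{\rm sc}(\Delta_g)$.*

In case (1), Sogge's bounds [So] are thus attained by true eigenfunctions for $2<p\le\frac{2(d+1)}{d-1}$. On surfaces we obtain a generic converse to the QUE conjecture.

**Corollary 1.4.** *Let $M$ be a closed surface, and let $\mathcal E$ be the $C^2$-open set of smooth metrics that have an elliptic closed geodesic. For a $C^\infty$-generic $g\in\mathcal E$ there is a closed geodesic $\gamma$ with $\delta_\gamma^{\rm sym}\in\mathcal M_{\rm sc}(\Delta_g)$. Such metrics are $C^2$-dense in the complement of the $C^2$-closure of the Anosov metrics.*

Finally, we return to the round sphere. The space $G$ of oriented closed geodesics of $\mathbb S^2$ is a symplectic two-sphere, on which $\iota$ acts as the antipodal map. Probability measures on $S^*\mathbb S^2$ invariant under the geodesic flow correspond to probability measures on $G$. Let $\mathcal I(V)\in C^\infty(G)$ be the average of $V$ along geodesics. Let $\mathcal P_V$ be the set of probability measures on $G$ that are

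- invariant under $\iota$,
- invariant under the Hamiltonian flow of $\mathcal I(V)$, and
- supported in a single level set of $\mathcal I(V)$.

**Theorem 1.5.** *For generic $V\in C^\infty(\mathbb S^2;\mathbb R)$,*
$$\mathcal M_{\rm sc}(\Delta+V)=\mathcal P_V .$$

The invariance under the flow of $\mathcal I(V)$ is due to Macià and Rivière [MR1]. The new point is that every measure in $\mathcal P_V$ occurs, including all mixtures of different components of a level set.

The closest earlier results move eigenvalues with a parameter. Hassell [Ha] disproved QUE in this way for almost every stadium. Gomes [Go] showed that almost every member of suitable families of KAM systems is not quantum ergodic. Gomes and Hassell [GH] showed, for such families in dimension two, that almost every invariant torus receives positive mass from some semiclassical measure. Theorem 1.3 identifies the whole measure, for every Diophantine torus and in every dimension.

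Our notion of genericity is topological, whereas theirs is measure-theoretic, so neither result implies the other. We obtain no information on the density of our subsequences. Nor do we compute $\mathcal M_{\rm qm}(H)$ in general; in particular, nothing is claimed about the validity of QUE in negative curvature.

Turning an approximate solution into an exact one, by dividing the error by the solution, is a classical device in counterexamples to unique continuation [Me]. Exact eigenfunctions of a fixed smooth metric with prescribed nodal behavior are constructed in the recent preprint [OA]. The difficulty here is that an arbitrary quasimode has zeros and may be negligible on most of $M$. We deal with this by a weighted resolvent estimate, which is a deterministic form of Wegner's spectral averaging [Weg].

### Outline of the paper

Section 2 collects elementary facts on perturbations of the Laplacian. In Section 3 we turn quasimodes into exact eigenfunctions. Section 4 contains the Baire category argument. In Section 5 we construct quasimodes on $\mathbb S^2$. The main theorems are proved in Section 6, and Appendix A recalls the classical quasimodes.

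## 2. Perturbations of the Laplacian

We identify functions with half-densities by means of the metric in use, and we fix one Weyl quantization defined through charts. This allows us to compare $L^2$ norms and Wigner distributions for different metrics. We use the semiclassical calculus of [Zw].

In Sections 2 and 3, $\mathcal B$ is a set of pairs $(g,V)$ that is compact in the $C^\infty$ topology, and $H=\Delta_g+V$. Constants are uniform over $\mathcal B$.

**Lemma 2.1.** *Let $\lambda\ge1$.*

1. *$H$ has at most $C\lambda^d$ eigenvalues below $\lambda^2$.*
2. *Let $q,F,\varphi$ be smooth, with $|q|\le2$ and $(H-\lambda^2+q)\varphi=F$. Then*
$$\|\varphi\|_{C^1}\le C\lambda^d\big(\|\varphi\|_{L^2}+\|F\|_{L^\infty}\big).$$
*Moreover, for every $k$ there is $j=j(k,d)$ such that*
$$\|\varphi\|_{C^k}\le C_k(\lambda+\|q\|_{C^j})^{j}\big(\|\varphi\|_{L^2}+\|F\|_{C^j}\big).$$
3. *If $v$ lies in the range of $\mathbf 1_{[-1,1]}(H-\lambda^2)$, then $\|v\|_{C^j}\le C_j\lambda^{j+d}\|v\|_{L^2}$.*

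*Proof.* Part (1) is the Weyl upper bound.

For (2), rescale a ball of radius comparable to $\lambda^{-1}$ to unit size. The equation becomes uniformly elliptic with bounded lower-order terms. Interior $W^{2,p}$ estimates give
$$\sup|\varphi|+\lambda^{-1}\sup|\nabla\varphi|\le C\big(\lambda^{d/2}\|\varphi\|_{L^2}+\lambda^{-2}\|F\|_{L^\infty}\big).$$
Since $d/2+1\le d$, the first inequality follows. The second follows from Sobolev embedding after iterating
$$\|\varphi\|_{H^{i+2}}\le C\big((\lambda^2+\|q\|_{C^i})\|\varphi\|_{H^i}+\|F\|_{H^i}\big).$$

Part (3) follows from $\|v\|_{H^i}\le C_i\lambda^i\|v\|_{L^2}$ and Sobolev embedding. ∎

At a fixed energy, a small potential can be traded for a conformal factor.

**Lemma 2.2.** *Let $j>d/2+1$ be an integer and set $m=(d-2)/2$. There are $c,C>0$ with the following property. If $\lambda\ge1$ and $W$ is smooth and real with $\|W\|_{H^j}\le c$, then there is a smooth real $\sigma$ such that $\|\sigma\|_{H^j}\le C\|W\|_{H^j}$ and*
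$$\ker(\Delta_{e^{2\sigma}g}-\lambda^2)=e^{-m\sigma}\ker(\Delta_g+W-\lambda^2).$$

*Proof.* A direct computation gives
$$\Delta_{e^{2\sigma}g}(e^{-m\sigma}\psi)=e^{-(m+2)\sigma}\big(\Delta_g-m\Delta_g\sigma+m^2|\nabla\sigma|^2\big)\psi .$$
It therefore suffices to solve
$$(m\Delta_g+2\lambda^2)\sigma=-W+m^2|\nabla\sigma|^2-\lambda^2(e^{2\sigma}-1-2\sigma).$$

If $d=2$, take $\sigma=\frac12\log(1-\lambda^{-2}W)$.

If $d\ge3$, let $T=(m\Delta_g+2\lambda^2)^{-1}$. The operators $T:H^{j-1}\to H^j$ and $\lambda^2T:H^j\to H^j$ are bounded uniformly in $\lambda\ge1$. Both $H^{j-1}$ and $H^j$ are algebras, and the nonlinear terms vanish to second order at $\sigma=0$. For small $c$, the contraction principle gives a solution in a ball of radius $C\|W\|_{H^j}$ in $H^j$. It is smooth by elliptic regularity. ∎

Next we separate a given eigenfunction from the rest of its eigenspace.

**Lemma 2.3.** *Let $\psi$ be a real normalized eigenfunction of $H$ with eigenvalue $E$. For all $k$ and $\eta>0$ there is a smooth real $W$ with $\|W\|_{C^k}<\eta$ such that $E$ is a simple eigenvalue of $H+W$, with a real normalized eigenfunction $\psi'$ satisfying $\|\psi'-\psi\|_{L^2}<\eta$.*

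*Proof.* Let $\mathcal K$ be the space of real eigenfunctions with eigenvalue $E$. We claim that any $v\in\mathcal K$ vanishing on $\psi^{-1}(0)$ is a multiple of $\psi$.

Let $D$ be a component of $\{\psi\neq0\}$. The restrictions of $v$ and $\psi$ belong to $H^1_0(D)$ and solve the eigenvalue equation there. Since $\psi$ has constant sign on $D$, the number $E$ is the lowest Dirichlet eigenvalue of $D$, which is simple. Hence $v$ is a multiple of $\psi$ on $D$, and then on $M$ by unique continuation.

By the claim, there are finitely many zeros $x_i$ of $\psi$ such that the nonnegative form $\sum_iv(x_i)^2$ on $\mathcal K$ has kernel exactly $\mathbb R\psi$. Let $F$ be a smooth function sufficiently close to $\sum_i\delta_{x_i}$. Then the form $\int Fv^2$ on $\mathcal K$ has a simple lowest eigenvalue, with a unit eigenvector $v_0$ within $\eta/2$ of $\psi$.

By analytic perturbation theory, for small $t>0$ the operator $H+tF$ has a simple eigenvalue $E(t)=E+O(t)$ whose eigenfunction tends to $v_0$ as $t\to0$. Take $W=tF+E-E(t)$. ∎

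## 3. Exact eigenfunctions from quasimodes

The following theorem is the heart of the paper.

**Theorem 3.1.** *Let $k,K\ge1$ be integers. There are $N$ and $\lambda_0$ with the following property. Suppose that $(g,V)\in\mathcal B$, that $\lambda\ge\lambda_0$, and that $u\in H^2(M)$ is real with*
$$\|u\|_{L^2}=1,\qquad\|(H-\lambda^2)u\|_{L^2}\le\lambda^{-N}.$$
*Then there are smooth real functions $W$ and $\psi$ such that*
$$(H+W)\psi=\lambda^2\psi,\qquad \|W\|_{C^k}\le\lambda^{-K},\qquad\|\psi-u\|_{L^2}\le\lambda^{-K}.$$

The idea is to replace $u$ by a function $\psi$ whose error is an explicit multiple of $\psi$ where $u$ is small. On the rest of $M$, $\psi$ will stay so close to $u$ that we may divide by it.

*Proof.* **I. Parameters and cutoff.** Replace $u$ by $\mathbf 1_{[-1,1]}(H-\lambda^2)u$. This function is real and differs from $u$ by at most $\lambda^{-N}$ in $L^2$. Put $f=(H-\lambda^2)u$. By Lemma 2.1(3),
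$$\|u\|_{C^j}\le C_j\lambda^{j+d},\qquad\|f\|_{C^j}\le C_j\lambda^{j+d-N}.\tag{3.1}$$

Let $\theta\in(0,1]$ be a power of $\lambda^{-1}$, to be fixed in step IV, and set
$$\tau=\lambda^{-K-2d},\qquad r=\tau\lambda^{-d-2},\qquad\varepsilon=\theta\,r^d\lambda^{-2d-2}.$$
Once $\theta$ is fixed, we choose $N\geq K+1$ so large that (3.1) gives $\|f\|_{L^\infty}\le\varepsilon\tau$. No constant or exponent below depends on $\theta$ or $N$.

Let $Z=\{|u|\ge\tau\}$, and let $Z_\rho$ be its $\rho$-neighborhood. Choose a smooth function $0\le\chi\le1$ such that
$$\chi=1\text{ on }Z_r,\qquad\operatorname{supp}\chi\subset Z_{3r},\qquad\|\chi\|_{C^j}\le C_jr^{-j}.$$
Define the positive weight $w=\varepsilon+\theta\chi\le2$.

**II. A weighted resolvent estimate.** The operator
$$A=w^{-1/2}(H-\lambda^2)w^{-1/2}$$
is elliptic and self-adjoint. By the min–max principle it has as many negative eigenvalues as $H-\lambda^2$, hence at most $C\lambda^d$. So there is $s\in[\frac12,1]$ such that
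$$\operatorname{dist}(-s,\operatorname{Spec}A)\ge c\lambda^{-d}.$$

Since $H-\lambda^2+sw=w^{1/2}(A+s)w^{1/2}$, the equation
$$(H-\lambda^2+sw)\varphi=F,\qquad F:=-f-s\varepsilon(1-\chi)u,\tag{3.2}$$
has a unique solution $\varphi$. It is smooth and real, and
$$\|w^{1/2}\varphi\|_{L^2}\le C\lambda^d\|w^{-1/2}F\|_{L^2}.$$

We have $|(1-\chi)u|\le\tau$, so $|F|\le2\varepsilon\tau$. As $w\ge\varepsilon$, it follows that $\|w^{1/2}\varphi\|_{L^2}\le C\lambda^d\varepsilon^{1/2}\tau$. Using $w\ge\varepsilon$ on $M$ and $w\ge\theta$ on $Z_r$, we obtain
$$\|\varphi\|_{L^2(M)}\le C\lambda^d\tau,\qquad\|\varphi\|_{L^2(Z_r)}\le C\lambda^d(\varepsilon/\theta)^{1/2}\tau=Cr^{d/2}\lambda^{-1}\tau.\tag{3.3}$$
The first inequality of Lemma 2.1(2), which involves no derivatives of $w$, gives
$$\|\varphi\|_{C^1}\le C\lambda^{2d}\tau.\tag{3.4}$$

**III. The corrected function does not vanish on $\operatorname{supp}\chi$.** Put $\psi=u+\varphi$. Let $x\in\operatorname{supp}\chi$, and choose $x_0\in Z$ within distance $3r$ of $x$. By (3.1),
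$$|u(x)|\ge\tau-Cr\lambda^{d+1}=\tau-C\tau\lambda^{-1}.$$
The ball $B(x_0,r)$ lies in $Z_r$. Hence (3.3) and (3.4) give
$$|\varphi(x)|\le\inf_{B(x_0,r)}|\varphi|+4r\|\nabla\varphi\|_{L^\infty}\le C\tau\lambda^{-1}+Cr\lambda^{2d}\tau\le C\tau\lambda^{-1}.$$
Thus, for large $\lambda$,
$$|\psi|\ge\tau/2\quad\text{on }\operatorname{supp}\chi.\tag{3.5}$$

**IV. The potential.** By (3.2),
$$(H-\lambda^2)\psi=-s\varepsilon(1-\chi)u-s(\varepsilon+\theta\chi)\varphi=-s\varepsilon(1-\chi)\psi-s(\varepsilon+\theta)\chi\varphi .$$
Therefore $(H+W)\psi=\lambda^2\psi$ for
$$W=s\varepsilon(1-\chi)+s(\varepsilon+\theta)\frac{\chi\varphi}{\psi},$$
and $W$ is smooth by (3.5).

Each $C^j$ norm of $u$, $\chi$, $w$ and $F$ is bounded by a power of $\lambda$ depending only on $j,d,K$. By Lemma 2.1(2), the same is true of $\varphi$. Together with (3.5), this gives $D=D(k,d,K)$ such that, for large $\lambda$,
$$\|1-\chi\|_{C^k}+\|\chi\varphi/\psi\|_{C^k}\le\lambda^D .$$
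Now take $\theta=\lambda^{-D-K-1}$. Since $\varepsilon\le\theta$, we get $\|W\|_{C^k}\le2\lambda^{-K-1}$. By (3.3), the distance from $\psi$ to the original function $u$ is at most $C\lambda^{-K-d}+\lambda^{-N}$. Both quantities are at most $\lambda^{-K}$ for large $\lambda$. ∎

We shall need this result for a varying sequence of operators.

**Proposition 3.2.** *Let $H_n\to H$ in $\mathcal X$ and $\lambda_n\to\infty$. Let $u_n$ be real and normalized, with*
$$\|(H_n-\lambda_n^2)u_n\|_{L^2}=O(\lambda_n^{-\infty}).\tag{3.6}$$
*For large $n$ there is $H_n'\in\mathcal X$ having $\lambda_n^2$ as a simple eigenvalue, with a real normalized eigenfunction $\psi_n$. The coefficients of $H_n'-H_n$ are $O(\lambda_n^{-\infty})$ in every $C^k$ norm, and $\|\psi_n-u_n\|_{L^2}=O(\lambda_n^{-\infty})$.*

*Proof.* The coefficients of the $H_n$ and of $H$ form a compact set $\mathcal B$. Fix an integer $m\geq1$, and apply Theorem 3.1 with $k$ and $K$ large in terms of $m$. Normalize the resulting eigenfunction, and make its eigenvalue simple by Lemma 2.3. In cases (C) and (M), use Lemma 2.2 to replace the total potential by a conformal factor. This preserves the dimension of the eigenspace.

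For all $n$ beyond some $n_m$, we obtain an operator and an eigenfunction whose errors are at most $\lambda_n^{-m}$, in $C^m$ and in $L^2$ respectively. For each $n$, use the largest $m\le n$ with $n\ge n_m$. ∎

## 4. Semiclassical defect measures for generic perturbations

**Theorem 4.1.** *There is a residual set $\mathcal R\subset\mathcal X$ such that every $H\in\mathcal R$ has simple spectrum and satisfies the following.*

*Let $H_n\to H$ and $(\lambda_n,u_n)$ be as in Proposition 3.2, and assume that $W_{1/\lambda_n}[u_n]\to\mu$. Then $\mu$ is the semiclassical defect measure of a sequence of eigenfunctions of $H$. If in addition $\lambda_n^{(d-1)/4}\|u_n\|_{L^1}$ is bounded, the eigenfunctions can be chosen with the same property.*

*Proof.* Fix a countable set $\mathcal D\subset C_c^\infty(T^*M)$ that is dense for the uniform norm. Since $\limsup_{h\to0}\|\operatorname{Op}_h(a)\|\le\sup|a|$, convergence of Wigner distributions can be tested on $\mathcal D$.

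A *condition* $\kappa$ consists of the following data:

- finitely many $a_i\in\mathcal D$, and open discs $D_i\subset\mathbb C$ with rational centers and radii;
- an integer $R\geq1$;
- an element $B\in\mathbb N\cup\{\infty\}$.

There are countably many conditions. Let $U_\kappa$ be the set of $H\in\mathcal X$ that have a simple eigenvalue $\lambda^2$, with $\lambda>R$, whose normalized eigenfunction $\psi$ satisfies
$$W_{1/\lambda}[\psi](a_i)\in D_i\ \text{ for all }i,\qquad\lambda^{(d-1)/4}\|\psi\|_{L^1}<B .$$
A simple eigenvalue and its spectral projector depend continuously on the operator. Hence $U_\kappa$ is open, and its boundary $\partial U_\kappa$ is closed and nowhere dense.

The operators with simple spectrum form a residual subset of $\mathcal X$ [Uh, BU]. Let $\mathcal R$ be this subset with $\bigcup_\kappa\partial U_\kappa$ removed.

Now let $H\in\mathcal R$ and let $H_n,u_n,\mu$ be as in the statement. Consider any condition $\kappa$ such that $\int a_i\,d\mu\in D_i$ for all $i$. We take $B=\infty$ in general, and a fixed sufficiently large integer $B$ under the additional assumption.

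Proposition 3.2 gives operators $H_n'\to H$ that belong to $U_\kappa$ for large $n$. Thus $H\in\overline{U_\kappa}$. Since $H\notin\partial U_\kappa$, we conclude that $H\in U_\kappa$.

Let the $a_i$ exhaust $\mathcal D$, let the discs shrink, and let $R\to\infty$. This produces the required eigenfunctions of $H$. ∎

## 5. Quasimodes on the sphere $\mathbb S^2$

In this section $\Delta$ is the round Laplacian, $\lambda_\ell^2=\ell(\ell+1)$ and $h=\lambda_\ell^{-1}$. Let $\Pi$ be the projector onto $\ker(\Delta-\lambda_\ell^2)$. The reduced resolvent $R=(\Delta-\lambda_\ell^2)^{-1}(1-\Pi)$ has norm $O(h)$.

We use Weinstein's averaging method [We]. With $A=(\Delta+\frac14)^{1/2}$, set
$$X^\sharp=\frac1{2\pi}\int_0^{2\pi}e^{-itA}Xe^{itA}\,dt .$$
Then $[X^\sharp,\Delta]=0$ and $\Pi X\Pi=X^\sharp\Pi$. Suppose that $X$ is a semiclassical pseudodifferential operator, compactly microlocalized away from the zero section, with symbol $a$. By Egorov's theorem, $X^\sharp$ is an operator of the same kind. Its principal symbol is $\mathcal I(a)$, the average of $a$ along the geodesic flow.

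**Lemma 5.1.** *Let $B=V+B_0$, where $V$ is a smooth real function and $B_0$ is a self-adjoint, compactly microlocalized semiclassical pseudodifferential operator, possibly zero. Let $b$ be the principal symbol of $B$. Suppose that $\ell_n\to\infty$, that $c_n\to c$, that the real potentials $V_n$ tend to $0$ in $C^\infty$, and that*
$$(\Delta+B+V_n)\psi_n=(\lambda_{\ell_n}^2+c_n)\psi_n,\qquad\|\psi_n\|_{L^2}=1.$$
*Then:*

1. *$\operatorname{WF}_h(\psi_n)\subset S^*\mathbb S^2\cap\{\mathcal I(b)=c\}$.*
2. *Every semiclassical measure of $(\psi_n)$ is invariant under the geodesic flow and under the Hamiltonian flow of $\mathcal I(b)$.*

*Moreover:*

3. *If $c$ is any value taken by $\mathcal I(b)$ on $S^*\mathbb S^2$, then $\operatorname{dist}(\lambda_\ell^2+c,\operatorname{Spec}(\Delta+B))\to0$ as $\ell\to\infty$.*

*Proof.* (1) Ellipticity gives $\operatorname{WF}_h(\psi_n)\subset S^*\mathbb S^2$. Put $T=B+V_n-c_n$ and drop the index $n$. The equation is equivalent to
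$$(1-\Pi)\psi=-RT\psi,\qquad\Pi T\psi=0.\tag{5.1}$$

Let $\Omega=\{\xi\ne0,\ \mathcal I(b)\ne c\}$, an open set invariant under the geodesic flow. We prove by induction on $k$ that $\|X\psi\|=O(h^k)$ for every bounded family of pseudodifferential operators $X$ microlocalized in a fixed compact subset of $\Omega$. The case $k=0$ is clear.

Given $X$, averaging a suitable cutoff gives an operator $Y$ that commutes with $\Delta$, is compactly microlocalized in $\Omega$, and is microlocally the identity near $\operatorname{WF}_h(X)$. By (5.1) and the induction hypothesis,
$$X(1-\Pi)\psi=-XR\,YT\psi+O(h^\infty)=O(h^{k+1}).$$
This holds for every admissible $X$, and in particular for $YT$. The second equation in (5.1) then gives
$$(YT)^\sharp\Pi\psi=-\Pi\,YT(1-\Pi)\psi=O(h^{k+1}).$$
For large $n$, the operator $(YT)^\sharp$ is uniformly elliptic on $\operatorname{WF}_h(X)$. Hence $X\Pi\psi=O(h^{k+1})$, which completes the induction.

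(2) This is the argument of [MR1]. Invariance under the geodesic flow is standard. For $a\in C_c^\infty(T^*\mathbb S^2\setminus0)$, the equation gives
$$\langle\psi,[T,\operatorname{Op}_h(a)^\sharp]\psi\rangle=0 .$$
Dividing by $h$ and passing to the limit, we get $\int\{b,\mathcal I(a)\}\,d\mu=0$. By invariance under the geodesic flow, this integral equals $\int\{\mathcal I(b),a\}\,d\mu$.

(3) Choose $\gamma$ with $\mathcal I(b)(\gamma)=c$. Let $e$ be the normalized highest weight harmonic of degree $\ell$ along $\gamma$. Its semiclassical measure is $\delta_\gamma$, so $\|(B^\sharp-c)e\|\to0$. Hence
$$(\Delta+B-\lambda_\ell^2-c)(e-RBe)=(B^\sharp-c)e+O(h)=o(1).$$
Since $\|e-RBe\|\to1$, the claim follows from the spectral theorem. ∎

The function $\mathcal I(V)$ is $\iota$-invariant, so it descends to $G/\iota\simeq\mathbb{RP}^2$. Let $c$ be a regular value in its range, and let $C_1,\dots,C_m\subset\mathbb{RP}^2$ be the components of the corresponding level set.

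Each $C_i$ is a two-sided circle. It therefore separates $\mathbb{RP}^2$ and lifts to two periodic orbits of $\mathcal I(V)$ in $G$, exchanged by $\iota$. Their union carries exactly one probability measure $\nu_i$ invariant under both $\iota$ and the flow.

**Theorem 5.2.** *Let $p_i\ge0$ with $\sum p_i=1$. There are real potentials $V_\ell\to V$ in $C^\infty$ and real normalized functions $u_\ell$ such that*
$$\|(\Delta+V_\ell-\lambda_\ell^2-c)u_\ell\|_{L^2}=O(\ell^{-\infty}),\qquad W_h[u_\ell]\to\sum_ip_i\nu_i .$$

*Proof.* **I. Isolating each component.** The function $\mathcal I(V)-c$ changes sign across $C_i$, and $C_i$ separates. So there is $b_i\in C^\infty(\mathbb{RP}^2;\mathbb R)$ that vanishes near $C_i$ and satisfies
$$\{\mathcal I(V)+b_i=c\}=C_i .$$
Extend $b_i$ homogeneously to $T^*\mathbb S^2\setminus0$, cut it off near $|\xi|=1$, and quantize it. After symmetrization we obtain a self-adjoint operator $B_i$ that commutes with complex conjugation. Its wavefront set is disjoint from the geodesics belonging to $C_i$.

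The Funk transform $\mathcal I:C^\infty(\mathbb S^2)\to C^\infty(\mathbb{RP}^2)$ is onto [Gu]. Choose smooth real functions $F_1,\dots,F_m$ with $\mathcal I(F_j)=\delta_{ij}$ on $C_i$. For $t\in\mathbb R^m$, define
$$H_i(t)=\Delta+V+\sum_jt_jF_j+B_i .$$

Consider any sequence of real normalized eigenfunctions $\psi$ of $H_i(t)$, with $\ell\to\infty$, $t\to0$ and eigenvalue $\lambda_\ell^2+c+o(1)$. By Lemma 5.1(1), its wavefront set lies on the geodesics belonging to $C_i$. By Lemma 5.1(2) and reality, its semiclassical measure is $\nu_i$. Thus
$$\|B_i\psi\|_{L^2}=O(\ell^{-\infty}),\qquad W_h[\psi]\to\nu_i,\qquad\langle\psi,F_j\psi\rangle\to\delta_{ij}.\tag{5.2}$$

**II. Bringing the components into resonance.** By Lemma 5.1(3), there are $\eta_\ell\to0^+$ and indices $k_i(\ell)$ such that the $k_i(\ell)$-th eigenvalue $E_i(t)$ of $H_i(t)$ satisfies
$$|E_i(0)-\lambda_\ell^2-c|\le\eta_\ell^2 .$$
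Let $t$ range over the cube $Q_\ell=[-\eta_\ell,\eta_\ell]^m$. There $E_i$ is continuous and $E_i(t)=\lambda_\ell^2+c+O(\eta_\ell)$. Since (5.2) holds along every sequence of parameters, it holds uniformly on $Q_\ell$.

The function $s\mapsto E_i(st)$ is piecewise analytic on $[0,1]$. Its derivative equals $\langle\psi,\sum_jt_jF_j\psi\rangle$ for some real normalized eigenfunction $\psi$ with eigenvalue $E_i(st)$. Integrating and using (5.2), we find
$$E_i(t)-\lambda_\ell^2-c=t_i+o(\eta_\ell)\qquad\text{uniformly on }Q_\ell .$$
For large $\ell$, the map $t\mapsto\big(t_i-E_i(t)+\lambda_\ell^2+c\big)_i$ therefore sends $Q_\ell$ into itself. By Brouwer's theorem there is $t^\ell\in Q_\ell$ such that $E_i(t^\ell)=\lambda_\ell^2+c$ for all $i$.

**III. Superposition.** Let $\psi_i$ be a real normalized eigenfunction of $H_i(t^\ell)$ with this eigenvalue. Put
$$V_\ell=V+\sum_jt_j^\ell F_j,\qquad u_\ell=\sum_i\sqrt{p_i}\,\psi_i .$$
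By (5.2),
$$(\Delta+V_\ell-\lambda_\ell^2-c)u_\ell=-\sum_i\sqrt{p_i}\,B_i\psi_i=O(\ell^{-\infty}).$$
The $\psi_i$ have disjoint wavefront sets. Hence $\|u_\ell\|_{L^2}\to1$ and $W_h[u_\ell]\to\sum p_i\nu_i$. It remains only to normalize $u_\ell$. ∎

## 6. Proofs of main theorems

### 6.1. Proof of Theorems 1.2 and 1.1

Theorem 1.2 is Proposition 3.2 with $H_n=H$.

Let $H\in\mathcal R$. Theorem 4.1 with $H_n=H$ gives $\mathcal M_{\rm qm}(H)\subset\mathcal M_{\rm sc}(H)$. Conversely, the spectrum of $H$ is simple, so its eigenfunctions are real up to constant phases. They are therefore real quasimodes, and $\mathcal M_{\rm sc}(H)\subset\mathcal M_{\rm qm}(H)$. ∎

### 6.2. Proof of Theorem 1.3

Let $\Delta_g\in\mathcal R$. Part (2) follows from Theorem A.1(2), Lemma A.2 and Theorem 1.1.

For part (1), choose neighborhoods $U_i$ of the images of the $\gamma_i$, and cutoffs $\chi_i$ with disjoint supports such that $\chi_i=1$ on $U_i$. Theorem A.1(1) and Lemma A.2 give real quasimodes $(\lambda_{i,n},u_{i,n})$ of $\Delta_g$, supported in $U_i$, with measures $\delta_{\gamma_i}^{\rm sym}$. They can be indexed so that
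$$\lambda_{i,n}=n+O(1),\qquad\|u_{i,n}\|_{L^1}=O(n^{-(d-1)/4}).$$
Set
$$g_n=e^{2\sigma_n}g,\qquad\sigma_n=\sum_i\chi_i\log(\lambda_{i,n}/n).$$
Then $g_n\to g$ in $C^\infty$, and $\Delta_{g_n}=(n/\lambda_{i,n})^2\Delta_g$ on $U_i$.

After normalization, $u_n=\sum_i\sqrt{p_i}\,u_{i,n}$ thus satisfies (3.6) with $H_n=\Delta_{g_n}$ and $\lambda_n=n$. Its measure is $\sum p_i\delta_{\gamma_i}^{\rm sym}$. Theorem 4.1 gives eigenfunctions $\psi$ of $\Delta_g$ with this measure and with $\|\psi\|_{L^1}\le C\lambda^{-(d-1)/4}$.

Hölder's inequality and $\|\psi\|_{L^2}=1$ give $\|\psi\|_{L^p}\ge\|\psi\|_{L^1}^{-(1-2/p)}$, which is the stated bound. ∎

### 6.3. Proof of Corollary 1.4

Here *elliptic* means that the eigenvalues of the linear Poincaré map are non-real and of modulus one. By the bumpy metric theorem [Ano], for a $C^\infty$-generic metric no closed geodesic has a root of unity among these eigenvalues. On a surface, every elliptic closed geodesic of such a metric is nonresonant. Theorem 1.3 now gives the first assertion.

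Contreras and Mazzucchelli [CM] proved that, on a closed surface, the metrics that either have an elliptic closed geodesic or are Anosov form a $C^2$-dense set. A residual subset of the open set $\mathcal E$ is dense in $\mathcal E$, so the second assertion follows. ∎

### 6.4. Proof of Theorem 1.5

The Funk transform is a continuous surjection between Fréchet spaces, hence open. So for $V$ in an open dense set, $\mathcal I(V)$ is a Morse function on $\mathbb{RP}^2$ with distinct critical values. Fix such a $V$ with $\Delta+V\in\mathcal R$.

Every eigenvalue of $\Delta+V$ has the form $\lambda_\ell^2+c'$ with $|c'|\le\|V\|_{L^\infty}$. Along a subsequence we may assume that $c'$ converges. Lemma 5.1 with $B_0=0$, together with the reality of the eigenfunctions, gives $\mathcal M_{\rm sc}(\Delta+V)\subset\mathcal P_V$.

Conversely, let $\mu\in\mathcal P_V$ be supported in $\{\mathcal I(V)=c\}$.

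**Assume that $c$ is a regular value.** Then $\mu=\sum p_i\nu_i$ for some weights $p_i$. Theorems 5.2 and 4.1 give $\mu\in\mathcal M_{\rm sc}(\Delta+V)$.

**Assume that $c$ is a critical value.** The level set in $\mathbb{RP}^2$ consists of regular circles and of one component $\Gamma$ containing the unique critical point $z$ at that level. Every nonconstant orbit above $\Gamma$ converges to a lift of $z$. Hence the only $\iota$-invariant and flow-invariant probability measure above $\Gamma$ is $\nu_z$, the average of the two point masses above $z$. Thus $\mu$ is a convex combination of $\nu_z$ and of the measures of the regular circles.

Let $c'\to c$ through regular values. If $z$ is a local extremum, take $c'$ on the side where there are small level circles around $z$.

Each regular circle at level $c$ is the limit of a circle at level $c'$, and the corresponding measures converge. There is also a circle at level $c'$ lying in an arbitrarily small neighborhood of $\Gamma$. Any limit of its measures is invariant and carried by the preimage of $\Gamma$, so it equals $\nu_z$.

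Therefore $\mu$ is a limit of measures covered by the previous case. Since $\mathcal M_{\rm sc}(\Delta+V)$ is closed, the proof is complete. ∎

## Appendix A. Classical quasimodes

The following constructions are used only in Theorem 1.3 and Corollary 1.4.

**Theorem A.1.** *Let $g$ be a smooth metric on $M$.*

1. *([BL, Ra, CdV]) Let $\gamma$ be a nonresonant elliptic closed geodesic of length $L$, and let $U$ be a neighborhood of its image. There is a quasimode $(\lambda_k,u_k)$ of $\Delta_g$, supported in $U$, with semiclassical measure $\delta_\gamma$ and*
$$\lambda_k=2\pi k/L+O(1),\qquad\|u_k\|_{L^1}=O(\lambda_k^{-(d-1)/4}).$$
2. *([CdV, La, Po]) For every Diophantine torus $\Lambda$ there is a quasimode of $\Delta_g$ with semiclassical measure $m_\Lambda$.*

The functions in (1) are Gaussian beams of width $\lambda_k^{-1/2}$. Those in (2) come from the quantum Birkhoff normal form at $\Lambda$. Near $\Lambda$, the operator $h^2\Delta_g$ is microlocally conjugate to a Fourier multiplier acting on Floquet-periodic functions on $\mathbb T^d$, up to an error vanishing to infinite order at $(\xi,h)=(0,0)$. The quasimodes correspond to exponentials with momentum $\xi=O(h)$.

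**Lemma A.2.** *In both cases of Theorem A.1, the normalized real parts form a real quasimode. Its semiclassical measure is $\delta_\gamma^{\rm sym}$ or $m_\Lambda^{\rm sym}$ respectively, and $\|\operatorname{Re}u_k\|_{L^2}^2\to\frac12$.*

*Proof.* Let $\mu$ be the measure of $(u_k)$. Then $(\bar u_k)$ is a quasimode with measure $\iota_*\mu$. It suffices to show that $\mu$ and $\iota_*\mu$ have disjoint supports, since the cross terms then tend to zero.

Both supports are minimal sets of the flow, so they are disjoint or equal. Suppose they are equal. In linear coordinates on the circle or the torus, we have $\iota(\vartheta+t\omega)=\iota(\vartheta)-t\omega$. By minimality, $\iota(\vartheta)=\vartheta_0-\vartheta$ for some $\vartheta_0$. This map has a fixed point, whereas $\iota$ has none on $S^*M$. ∎
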